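\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Cir}{\mathcal{C}}
\newcommand{\hop}{\mathfrak{h}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\begin{center}
{\LARGE\bf The optimal Lieb--Schultz--Mattis bound\\[4pt] in higher dimensions}\\[15pt]
Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}
We show that a translation invariant, $SU(2)$ invariant spin system of length $L$, whose cross-section has $M$ sites and half-odd-integer spin, has a gap of at most $O((1+\log M)/L)$. This order is attained for every odd $M\le e^L$. In particular, the logarithm in the higher-dimensional Lieb--Schultz--Mattis theorem cannot be removed. In three or more dimensions it is already needed for one fixed, translation invariant interaction of finite range. The upper bound extends to any conserved charge at non-integer filling. For frustration-free Hamiltonians we improve it to $O(\log^2(LM)/L^2)$.

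\medskip
\noindent{\small\bf MSC numbers:} 82B10, 82B20, 81V70

\section{Introduction and main results}

An insulating magnet with an odd number of spins $1/2$ per unit cell cannot have a unique ground state with a gap that survives the thermodynamic limit. It may order, have gapless modes, or form a spin liquid with nearly degenerate ground states. In a finite sample each of these possibilities shows up as a low-lying level. Finite-volume spectra are what one computes when trying to tell them apart, so it is useful to know how high this level can lie.

We consider spin systems on $\Lambda=\Z_L\times\Gamma$, where the cross-section $\Gamma$ has $M$ sites. The Hamiltonian
\begin{equation}\label{ham}
H=\sum_{X\subset\Lambda}h_X
\end{equation}
has bounded terms of finite range and is translation invariant along $\Z_L$. For the moment we assume that it is $SU(2)$ invariant and that a cross-section carries half-odd-integer spin. If the ground state is unique, we denote the gap above it by $\gamma$.

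For the Heisenberg chain, Lieb, Schultz and Mattis \cite{LSM} proved $\gamma\le C/L$. Affleck and Lieb \cite{AL} extended this to general chains, and on a cylinder the argument gives $\gamma\le CM/L$. That says nothing when $M$ is of order $L$. After work on general fillings and flux insertion \cite{YOA,Osh}, Hastings \cite{Has} obtained
\begin{equation}\label{hastings}
\gamma\le C\,\frac{\log L}{L}\qquad\text{for } M=O(L^{d-1}).
\end{equation}
Nachtergaele and Sims \cite{NS2} gave a rigorous proof, and the obstruction was later recast as an index theorem \cite{BBDF}. The logarithm in \eqref{hastings} is absent in one dimension. Whether it can be dispensed with in $d>1$, at least for some class of models, is a question raised in \cite{NS2}. To our knowledge no model with $\gamma L\to\infty$ was known. We determine the optimal bound as a function of both $L$ and $M$.

\medskip
\noindent{\bf Main Result:}
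{\em
\begin{itemize}
\item[(i)] Every such system satisfies
\begin{equation}\label{main}
\gamma\le C\,\frac{1+\log M}{L}.
\end{equation}
\item[(ii)] For every even $L\ge4$ and every odd $M\le e^L$ there is such a system, with range and strength bounded independently of $L$ and $M$, that has a unique ground state and $\gamma\ge(1+\log M)/(3L)$.
\item[(iii)] For each $d\ge3$ there is a single translation invariant, $SU(2)$ invariant interaction of finite range on $\Z^d$, with half-odd-integer spin at each site, with the following property. For every large even $L$ there is an odd $W\le L$ such that on the torus $\Z_L\times\Z_W^{d-1}$ the ground state is unique and $\gamma\ge\log L/(40L)$.
\item[(iv)] If $H$ is frustration-free, then $\gamma\le C\log^2(LM)/L^2$.
\end{itemize}}

Parts (i) and (ii) show that the logarithm is real, and that it measures the cross-section and not the length. The bound \eqref{main} replaces the factor $M$ of Affleck and Lieb by $1+\log M$, and it improves \eqref{hastings} whenever $\log M=o(\log L)$. Part (iii) shows that \eqref{hastings} cannot be improved even for a fixed interaction. Part (iv) gives a class of models, in any dimension, whose gap is much smaller than $1/L$. Inverse-square bounds for gapless frustration-free systems are known for the gaps of subregions \cite{LL}. Part (iv) concerns the periodic system itself.

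The proof of (i) uses the method by which Bolina, Contucci, Nachtergaele and Starr \cite{BCNS} bounded the excitations of the 111 interface in the XXZ ferromagnet. They rotate the ground state $\psi$ by $e^{i\lambda F}$, where $F$ is the conserved charge weighted with a slowly varying profile, and let $\lambda\to0$. The variational principle then becomes
\begin{equation}\label{vp}
\gamma\,\Var(F)\le\av{F\psi,(H-E_0)F\psi},
\end{equation}
and the right side is controlled by the Dirichlet integral of the profile. In \cite{BCNS} the variance is estimated from below. We read \eqref{vp} in the other direction: if $\gamma\ge1/L$, then $\Var(F)=O(M)$, uniformly in $L$. We then dress $F$ as in \cite{Has,BBDF}, in such a way that the main error is $e^{-c\gamma L}$ times $1+\Var(F)^{1/2}$. Operator norms, which grow with $L$, appear only together with a factor $e^{-L}$. This gives \eqref{main}.

The examples use, as does \cite{BCNS}, a decomposition of a cylinder into independent one-dimensional sticks. A stick with gap $\mu$ responds to a change of its boundary condition with an energy of at least $e^{-\mu L}/L$. We couple $M$ sticks to one $\Z_2$ gauge field, so that they all see the same boundary condition. The state required by the Lieb--Schultz--Mattis argument is then the one with the other boundary condition, and it costs at least $Me^{-\mu L}/L$. Thus
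$$
\gamma\gtrsim\min\left(\mu,\;Me^{-\mu L}/L\right),
$$
and the best choice of $\mu$ is of order $(1+\log M)/L$.

In two dimensions we attain $\log L/L$ in two ways. One is a fixed interaction on a half-plane, translation invariant along the boundary. The other is a fully translation invariant interaction on $\Z_L\times\Z_{L+1}$, with bounded couplings that depend on $L$. We do not decide whether the logarithm can occur for a fixed and fully translation invariant interaction when $d=2$, or when all sides of the torus are comparable. In (iii) we have $W\sim2\pi L/\log L$. We also do not claim that the logarithms in (iv) are needed.

Section 2 contains the assumptions and the definition of the twist. The upper bounds (i) and (iv) are proved in Section 3. In Section 4 we construct a family of solvable spin models, and in Section 5 we use it to prove (ii) and (iii). Section 6 contains the computation for a single stick.

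\section{Spin systems on a cylinder}

Let $\Gamma$ be any set with $M$ elements and let $\Lambda=\Z_L\times\Gamma$. The sets $\{j\}\times\Gamma$ are the cross-sections, and the rings $\Z_L\times\{y\}$ are the sticks. Distances are always measured along $\Z_L$, and an interval of $\Z_L$ stands for the union of its cross-sections.

Each site $x$ carries a Hilbert space of finite dimension at least $2$, and a charge $q_x$, which is self-adjoint with integer eigenvalues. Let $Q_j$ be the total charge of the $j$th cross-section, and let $T$ be the translation by one step, so that $TQ_jT^*=Q_{j+1}$. We make the following assumptions on the self-adjoint terms in \eqref{ham}.
\begin{itemize}
\item[(H1)] $h_X=0$ unless $|X|\le k$ and $X$ lies in $r$ consecutive cross-sections. Moreover, $\sum_{X\ni x}\|h_X\|\le J$ and $\|q_x\|\le q$ for all $x$.
\item[(H2)] Each $h_X$ commutes with $\sum_jQ_j$.
\item[(H3)] $Th_XT^*=h_{X+1}$, where $X+1$ is the translate of $X$.
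\item[(H4)] $H$ has a unique normalized ground state $\psi$, with energy $E_0$ and gap $\gamma$.
\end{itemize}
In Sections 2 and 3 the positive constants $c,C,c_0,L_0$ depend only on $k,r,q,J$.

We write $\av{A}=\av{\psi,A\psi}$. Since $\psi$ is an eigenvector of $T$, the filling $\nu=\av{Q_j}$ does not depend on $j$. We assume that
$$
\delta={\rm dist}(\nu,\Z)>0 .
$$
Note that $M/\delta\ge2$. In the $SU(2)$ invariant case we take $q_x=S^{(3)}_x+\frac12$ at the sites with half-odd-integer spin and $q_x=S^{(3)}_x$ at the others. A unique ground state is a singlet, so $\delta=1/2$.

There is a trivial bound on the gap. The cyclic shift of an eigenbasis of a one-site density matrix is a unitary $u$ with $\av{u}=0$. Hence
\begin{equation}\label{trivial}
\gamma\le\av{u^*[H,u]}\le2J .
\end{equation}

Let $\ell=\lfloor L/20\rfloor$, and assume that $L\ge L_0$, so that $\ell\ge10r$. The profile of the twist is
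$$
\phi(j)=\begin{cases}
j/\ell&0\le j\le\ell,\\
1&\ell\le j\le10\ell,\\
11-j/\ell&10\ell\le j\le11\ell,\\
0&11\ell\le j\le L .
\end{cases}
$$
It has a rising and a falling ramp, which lie in the middle of the intervals
$$
I_-=[-3\ell,4\ell],\qquad I_+=[7\ell,14\ell].
$$
Let $\phi'$ be obtained from $\phi$ by moving the rising ramp one step to the right. Thus $\phi'(j)=\phi(j)-1/\ell$ for $1\le j\le\ell$, and $\phi'=\phi$ elsewhere. We put
\begin{equation}\label{FF'}
F=\sum_j\phi(j)Q_j,\qquad F'=\sum_j\phi'(j)Q_j,\qquad\text{so that}\quad\av{F}-\av{F'}=\nu .
\end{equation}

Finally, let $\alpha_t(A)=e^{itH}Ae^{-itH}$. If the supports of $A$ and $B$ are at distance at least $\ell$, the Lieb--Robinson bound \cite{LR,HK,NS1} gives
$$
\|[\alpha_t(A),B]\|\le2LM\|A\|\,\|B\|\sum_{n\ge\ell/r}\frac{(2kJ|t|)^n}{n!}.
$$
We can therefore fix $c_0$ so that, with $\tau=c_0L$,
\begin{equation}\label{LR}
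\|[\alpha_t(A),B]\|\le CLM\,|t|\,e^{-L}\,\|A\|\,\|B\|\qquad\text{for }|t|\le\tau .
\end{equation}
The same holds for the dynamics generated by any subset of the terms $h_X$.

\section{Bounds on the gap from above}

Suppose that the twist can be corrected near each ramp so that it leaves the ground state almost invariant. We first show that the filling is then almost an integer. The factorization in the proof is the one used in \cite{BBDF} for a twist with sharp steps.

\begin{lemma}[Factorization of the twist]\label{lem:fact}
Let $K_\pm$ be self-adjoint and supported in $I_\pm$. Suppose that
\begin{equation}\label{dressed}
\|(F+K_-+K_+-\av{F})\psi\|\le\varepsilon,\qquad
\|(F'+TK_-T^*+K_+-\av{F'})\psi\|\le\varepsilon,
\end{equation}
and that
\begin{equation}\label{cluster}
|\av{AB}-\av{A}\av{B}|\le\varepsilon
\end{equation}
for all unitaries $A,B$ whose supports are at distance at least $\ell$. Then $\delta\le4\varepsilon$.
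\end{lemma}

\begin{proof}
Define the unitaries
$$
V_\pm=\exp\Big(2\pi i\Big(K_\pm+\sum_{j\in I_\pm}\phi(j)Q_j\Big)\Big).
$$
Outside $I_-\cup I_+$ the profile $\phi$ takes only the values $0$ and $1$, and $e^{2\pi iQ_j}=1$. Operators with disjoint supports commute, so
$$
e^{2\pi i(F+K_-+K_+)}=V_-V_+ .
$$
We have $\phi'(j)=\phi(j-1)$ on $I_-+1$ and $\phi'=\phi$ on $I_+$. The same argument therefore gives
$$
e^{2\pi i(F'+TK_-T^*+K_+)}=TV_-T^*\,V_+ .
$$
For self-adjoint $A$ and real $a$ one has $|\av{e^{2\pi iA}}-e^{2\pi ia}|\le2\pi\|(A-a)\psi\|$. Also, $\av{TV_-T^*}=\av{V_-}$. By \eqref{dressed} and \eqref{cluster}, both $e^{2\pi i\av{F}}$ and $e^{2\pi i\av{F'}}$ lie within $(2\pi+1)\varepsilon$ of $\av{V_-}\av{V_+}$. By \eqref{FF'},
$$
4\delta\le|e^{2\pi i\nu}-1|\le2(2\pi+1)\varepsilon\le16\varepsilon .\qedhere
$$
\end{proof}

\begin{theorem}[Bound on the gap]\label{thm:upper}
Under the assumptions {\rm(H1)--(H4)},
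$$
\gamma\le C\,\frac{\log(M/\delta)}{L}.
$$
\end{theorem}

\begin{proof}
By \eqref{trivial} the claim holds if $L<L_0$ or $\log(M/\delta)>L/20$. It also holds if $\gamma\tau<4$. We assume that none of these is the case.

Let $g$ be the density of a centered Gaussian of variance $s^2=\tau/\gamma$, conditioned on $|t|\le\tau$. Before conditioning, the Fourier transform is at most $e^{-\gamma\tau/2}$ for $E\ge\gamma$, and the probability of $|t|>\tau$ is at most $2e^{-\gamma\tau/2}$. Hence
$$
\hat g(E)=\int g(t)e^{itE}dt\qquad\text{satisfies}\qquad|\hat g(E)|\le5e^{-\gamma\tau/2}\quad\text{for }E\ge\gamma .
$$
Put $\bar F=\int g(t)\alpha_t(F)\,dt$. Then $(\bar F-\av{F})\psi=\hat g(H-E_0)(F-\av{F})\psi$, and the vector $(F-\av{F})\psi$ is orthogonal to $\psi$. By Lemma \ref{lem:var}, which is proved below,
\begin{equation}\label{Fbar}
\|(\bar F-\av{F})\psi\|\le5e^{-\gamma\tau/2}\Var(F)^{1/2}\le C\sqrt M\,e^{-\gamma\tau/2}.
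\end{equation}

Next we localize $\bar F-F$. By (H2), a term $h_X$ commutes with $F$ if $\phi$ is constant on $X$, and in general $\|[h_X,F]\|\le C\|h_X\|/\ell$. Therefore
$$
i[H,F]=G_-+G_+,\qquad\|G_\pm\|\le CM,
$$
where $G_-$ and $G_+$ are supported within distance $r$ of the rising and the falling ramp. Consequently,
$$
\bar F=F+\int g(t)\int_0^t\alpha_{t'}(G_-+G_+)\,dt'\,dt .
$$
Let $\alpha^\pm_t$ be the dynamics generated by the terms with $X\subset I_\pm$, and define
$$
K_\pm=\int g(t)\int_0^t\alpha^\pm_{t'}(G_\pm)\,dt'\,dt .
$$
These operators are self-adjoint and supported in $I_\pm$. A term with $X\not\subset I_\pm$ is at distance at least $\ell$ from the support of $G_\pm$, and $\sum_X\|h_X\|\le JLM$. By Duhamel's formula and \eqref{LR}, for $|t|\le\tau$,
$$
\|\alpha_t(G_\pm)-\alpha_t^\pm(G_\pm)\|
\le\tau\sup_{|t'|\le\tau}\sum_{X\not\subset I_\pm}\|[h_X,\alpha^\pm_{t'}(G_\pm)]\|
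\le C(LM)^4e^{-L}.
$$
Hence $\|\bar F-F-K_--K_+\|\le C(LM)^5e^{-L}$.

By (H3) we have $i[H,F']=TG_-T^*+G_+$. The same estimates therefore apply to $F'$, with $TK_-T^*$ in place of $K_-$. Together with \eqref{Fbar} and Lemma \ref{lem:cluster}, this verifies the hypotheses of Lemma \ref{lem:fact}, and we obtain
$$
\delta\le C\sqrt M\,e^{-c_0\gamma L/2}+C(LM)^5e^{-L}.
$$
Since $M^5/\delta\le e^{L/4}$, the last term is at most $\delta/2$ if $L_0$ is large enough. Taking logarithms proves the theorem.
\end{proof}

The next lemma is the variational estimate of \cite{BCNS}, used as a bound on fluctuations.

\begin{lemma}[Fluctuations of the twist]\label{lem:var}
$\Var(F)=\|(F-\av{F})\psi\|^2\le CM/(\gamma L)$, and the same holds for $F'$.
\end{lemma}

\begin{proof}
By \eqref{vp}, which follows from the spectral theorem,
$$
\gamma\Var(F)\le\av{F\psi,(H-E_0)F\psi}=\frac12\sum_X\av{[F,[h_X,F]]}.
$$
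Fix $X$ and a site $x_0\in X$, and regard $\phi$ as a function on $\Lambda$. By (H2) we may replace $F$ in the double commutator by $\sum_{x\in X}(\phi(x)-\phi(x_0))q_x$, which has norm at most $kqr/\ell$. The sum is therefore at most $2(kqr/\ell)^2JLM\le CM/L$.
\end{proof}

We also need exponential clustering with a prefactor that does not grow with $L$. The proof is that of \cite{HK,NS1}, with the two kinds of error kept apart.

\begin{lemma}[Clustering]\label{lem:cluster}
Let $\gamma\tau\ge4$. If $A,B$ are unitaries whose supports are at distance at least $\ell$, then
$$
|\av{AB}-\av{A}\av{B}|\le2e^{-\gamma\tau/2}+CL^2Me^{-L}.
$$
\end{lemma}

\begin{proof}
By the spectral theorem,
$$
\Delta(t):=\av{[A,\alpha_t(B)]}=\int e^{itE}m(dE)-\int e^{-itE}m'(dE),
$$
where $m,m'$ are complex measures on $[\gamma,\infty)$ of total variation at most $1$. Both have total mass $\av{AB}-\av{A}\av{B}$. With $s^2=\tau/\gamma$,
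$$
\frac1{\pi i}\int_0^\infty\frac{\Delta(t)-\Delta(-t)}{t}\,e^{-t^2/2s^2}dt
=\int{\rm erf}\big(sE/\sqrt2\big)\,(m+m')(dE).
$$
For $E\ge\gamma$ the error function differs from $1$ by at most $e^{-\gamma\tau/2}$. So the right side is within $2e^{-\gamma\tau/2}$ of $2(\av{AB}-\av{A}\av{B})$. On the left, the range $t\le\tau$ contributes at most $CL^2Me^{-L}$, by \eqref{LR}. Since $|\Delta|\le2$, the range $t>\tau$ contributes at most $4(s^2/\tau^2)e^{-\gamma\tau/2}\le e^{-\gamma\tau/2}$.
\end{proof}

\subsection{Frustration-free Hamiltonians}

In a frustration-free system the correlation length is of order $\gamma^{-1/2}$ at most, as was shown by Gosset and Huang \cite{GH}. We use their polynomial filter in place of the time average. It does not produce self-adjoint corrections $K_\pm$, and an additional step is needed for that.

\begin{theorem}[Frustration-free bound]\label{thm:ff}
Assume {\rm(H1)--(H4)}. Suppose that $h_X\ge0$ and $h_X\psi=0$ for all $X$, and that each site belongs to at most $k$ sets $X$ with $h_X\ne0$. Then
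$$
\gamma\le C\,\frac{\log^2(LM/\delta)}{L^2}.
$$
\end{theorem}

\begin{proof}
By \eqref{trivial} we may assume $L\ge L_0$. Let $P_X$ be the projection onto the range of $h_X$. It commutes with the total charge, and $\sum_XP_X$ has the unique ground state $\psi$, with a gap of at least $\gamma/J$. Each support meets fewer than $k^2$ others. We can thus arrange the factors $1-P_X$ in at most $k^2$ layers, with disjoint supports within each layer. Let $\Pi$ be their product. The detectability lemma \cite{AALV}, in the form proved in \cite{AAV}, states that
$$
\|\Pi\xi\|^2\le\big(1+\gamma/(Jk^4)\big)^{-1}\|\xi\|^2\qquad\text{for }\xi\perp\psi .
$$
The operator $\bar\Pi=L^{-1}\sum_jT^j\Pi^*\Pi T^{-j}$ fixes $\psi$, and its remaining spectrum lies in $[0,1-c\gamma]$. A rescaled Chebyshev polynomial $p$ of degree $\lfloor\ell/(4k^2r)\rfloor$ satisfies $p(1)=1$ and
\begin{equation}\label{cheb}
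\big\|p(\bar\Pi)-\ket{\psi}\bra{\psi}\big\|\le\eta:=2e^{-cL\sqrt\gamma}.
\end{equation}
If $\eta>1/2$ there is nothing to prove, so we assume $\eta\le1/2$.

By a circuit we mean a product of at most $\ell/(2r)$ layers. Then $p(\bar\Pi)$ is a linear combination of circuits, with coefficients that sum to $1$ and are invariant under translations. Let a circuit $\Cir$ act on a vector $B\psi$. We go through its factors in the order in which they act, and call a factor active if it fails to commute with $B$ or overlaps an earlier active factor. An inactive factor can be moved to the right until it acts on $\psi$, and can then be deleted.

Suppose first that $A$ and $B$ have supports at distance at least $\ell$. The active factors then commute with $A$, and they fix $\psi$. Hence $\av{A\psi,\Cir B\psi}=\av{A\psi,B\psi}$, and \eqref{cheb} gives
\begin{equation}\label{GH}
|\av{A\psi,B\psi}-\av{A\psi,\psi}\av{\psi,B\psi}|\le\eta\,\|A\psi\|\,\|B\psi\| .
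\end{equation}
In particular, \eqref{cluster} holds with $\varepsilon=\eta$.

Now take $B=F$. The active factors lie in $I_-^0=[-\ell,2\ell]$ or in $I_+^0=[9\ell,12\ell]$. Let $\Cir_\pm$ be the product of all factors of $\Cir$ that are supported in $I^0_\pm$. The commutator $[\Cir_\pm,F]$ is supported in $I^0_\pm$, and $\Cir_\pm\psi=\psi$. Therefore
$$
\Cir F\psi=\Cir_-\Cir_+F\psi=\big(F+[\Cir_-,F]+[\Cir_+,F]\big)\psi .
$$
Summing over circuits, we find operators $A_\pm$ supported in $I^0_\pm$ such that
\begin{equation}\label{pF}
p(\bar\Pi)F\psi=(F+A_-+A_+)\psi,\qquad p(\bar\Pi)F'\psi=(F'+TA_-T^*+A_+)\psi .
\end{equation}
For the second identity we used the interval $I^0_-+1$ and the translation invariance of the coefficients.

The inner product of \eqref{pF} with $\psi$ gives $\av{A_-}+\av{A_+}=0$. We may thus subtract constants and assume $\av{A_\pm}=0$. By \eqref{cheb} and \eqref{pF} we have $\|(A_-+A_+)\psi\|\le CLM$. By \eqref{GH} the vectors $A_\pm\psi$ are almost orthogonal, so that $\|A_\pm\psi\|\le CLM$ as well.

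The complement of $I_\pm$ is at distance at least $\ell$ from $I^0_\pm$. By \eqref{GH} and Lemma \ref{lem:sa} below, there are self-adjoint $K_\pm$, supported in $I_\pm$, with
$$
\|(A_\pm-K_\pm)\psi\|\le\eta\|A_\pm\psi\|\le C\eta LM .
$$
Together with \eqref{cheb} and \eqref{pF}, this gives \eqref{dressed} with $\varepsilon=C\eta LM$. By Lemma \ref{lem:fact}, $\delta\le CLMe^{-cL\sqrt\gamma}$, which is the claim.
\end{proof}

The following lemma is a finite-dimensional form of a standard duality in modular theory.

\begin{lemma}[Self-adjoint replacement]\label{lem:sa}
Let $A$ be supported in $I\subset\Lambda$. There is a self-adjoint $K$, supported in $I$, such that
$$
\|(A-K)\psi\|\le\sup\big\{|\av{B\psi,A\psi}|\;:\;B\text{ supported in }\Lambda\setminus I,\ \|B\psi\|\le1\big\}.
$$
\end{lemma}

\begin{proof}
Choose $K$ to minimize the left side, and put $\zeta=(A-K)\psi$. Then ${\rm Re}\,\av{K'\psi,\zeta}=0$ for all self-adjoint $K'$ supported in $I$. In particular, $\|\zeta\|^2={\rm Re}\,\av{\zeta,A\psi}$. It therefore suffices to show that $\zeta=B\psi$ with $B$ supported outside $I$.

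Write $\psi$ and $\zeta$ as matrices $\Psi$ and $Z=(A-K)\Psi$, with rows labeled by a basis for $I$ and columns by a basis for $\Lambda\setminus I$. The orthogonality relation reads $Z\Psi^*+\Psi Z^*=0$. Let $R$ be the pseudo-inverse of $\Psi^*$. Then $\Psi\Psi^*R=\Psi$, and so
$$
Z=Z\Psi^*R=-\Psi Z^*R .
$$
Multiplication of $\Psi$ from the right is the action of an operator supported outside $I$.
\end{proof}

With $\delta=1/2$, Theorems \ref{thm:upper} and \ref{thm:ff} are parts (i) and (iv) of the Main Result.

\section{A solvable spin liquid}

We now construct $SU(2)$ invariant spin models that reduce to free fermions in a static $\Z_2$ gauge field. The method of solution is Kitaev's \cite{Kit}. Related models with a continuous symmetry were given in \cite{YL,LBKS}. Representing the gauge field by singlet bonds is familiar from the theory of resonating valence bonds \cite{MS}.

Let $\Lambda$ be a discrete torus, or a cylinder $\Z_L\times\{1,\dots,M\}$, with all periods at least $3$. We write $b$ for its nearest-neighbor bonds and $p$ for its elementary squares. By an orbital we mean a pair of fermion modes that transforms as a spin $1/2$. Each site $v$ carries finitely many matter orbitals $c_{v,a}$, and one further orbital $f_{v,b}$ for each bond $b\ni v$. Let $\mathcal F$ be the Fock space of all these modes, and let $P_v$ be the fermion parity at $v$. The Hilbert space of the spin system is
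$$
\Hil=\{\xi\in\mathcal F: P_v\xi=-\xi\text{ for all }v\}\cong\bigotimes_v\Hil_v,
$$
where $\Hil_v$ is the odd part of the Fock space at $v$. Only half-odd-integer spins occur in $\Hil_v$.

Even operators at different sites commute, and on $\Hil$ they generate the matrix algebras of the factors $\Hil_v$. A polynomial in the modes at a set $X$ that commutes with every $P_v$ is a sum of products of even one-site operators. It is therefore an ordinary spin observable with support $X$.

For a bond $b=(v,w)$, oriented in a positive coordinate direction, let $\Pi_b$ be the projection onto the vacuum of $f_{v,b}$ and $f_{w,b}$. Put
$$
B_b^*=\frac1{\sqrt2}\big(f^*_{v,b,\uparrow}f^*_{w,b,\downarrow}-f^*_{v,b,\downarrow}f^*_{w,b,\uparrow}\big),\qquad
U_b=B_b^*\Pi_b+\Pi_bB_b .
$$
On the four modes of the bond, $U_b$ exchanges the vacuum with a singlet and annihilates their orthogonal complement. Its eigenvalues $\pm1$ are simple, with eigenvectors of even parity, and its only other eigenvalue is $0$. The $U_b$ are $SU(2)$ invariant. They commute with each other and with the matter fermions. Moreover, $U_b$ anticommutes with $P_v$ and $P_w$.

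Let $\hop(u)$ be a Hermitian hopping matrix on the matter orbitals, of the following form. It connects orbitals at the same site or at neighboring sites, and every amplitude across a bond $b$ is multiplied by a variable $u_b$. The Hamiltonian is
\begin{equation}\label{model}
H=\sum_{\sigma=\uparrow,\downarrow}c_\sigma^*\,\hop(U)\,c_\sigma+\sum_b(1-U_b^2)+\sum_p\Big(1-\prod_{b\in p}U_b\Big).
\end{equation}
Each term commutes with every $P_v$. Thus $H$ defines an $SU(2)$ invariant spin interaction on $\Hil$, whose terms are supported on sites, bonds and squares.

We call a configuration $u$ with values $\pm1$ {\em flat} if its product around every square is $1$. Two configurations are {\em equivalent} if one is obtained from the other by repeatedly reversing all signs at a site. The equivalence class of a flat configuration is determined by its products $e^{i\theta_i}=\pm1$ around the periodic directions. Let $E(u)$ be twice the sum of the negative eigenvalues of $\hop(u)$. This is the ground state energy of the matter fermions, and it depends only on the class of $u$.

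\begin{theorem}[Spectrum of the spin model]\label{thm:model}
Let $|\Lambda|$ be even, let $u^*$ be flat, and let $0<g\le1$. Suppose that
\begin{itemize}
\item[(a)] $E(u)\ge E(u^*)$ for all $u$ with values $\pm1$,
\item[(b)] $E(u)\ge E(u^*)+g$ for all flat $u$ that are not equivalent to $u^*$,
\item[(c)] $\hop(u^*)$ has no eigenvalue in $(-g,g)$.
\end{itemize}
Then $H$ has a unique ground state in $\Hil$, and $\gamma\ge g$.
\end{theorem}

\begin{proof}
We first diagonalize $H$ on $\mathcal F$. The $U_b$ are conserved, so we fix their eigenvalues $u_b\in\{0,\pm1\}$. The energy $E(u)$ is the lowest eigenvalue of a many-body operator that is affine in $u$, and so it is concave. Hence (a) also holds when some of the $u_b$ vanish. The last two sums in \eqref{model} are nonnegative, and they add at least $1$ unless $u$ is flat.

By (b) and (c), the ground state space of $H$ on $\mathcal F$ is spanned by one vector $\Omega_u$ for each $u$ equivalent to $u^*$. All other eigenvalues are at least $E(u^*)+g$.

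The group $\Z_2^{|\Lambda|}$ generated by the $P_v$ commutes with $H$ and permutes the lines $\Cx\Omega_u$ transitively. Since $\Lambda$ is connected, the stabilizer of a line consists of the identity and the total parity. The total parity of $\Omega_u$ is $+1$, because the bond states are even and each filled matter level holds two fermions. The ground state space thus carries the representation induced from the trivial character of the stabilizer. It contains, exactly once, every character that equals $1$ on the total parity. Since $|\Lambda|$ is even, the character $P_v=-1$ is one of these.
\end{proof}

The spaces $\Hil_v$ are reducible representations of $SU(2)$, but this is inessential. Each embeds in $(\Cx^2)^{\otimes N}$ for a large odd $N$. Extend the terms of $H$ by zero, and add at every site $J+1$ times the projection onto the orthogonal complement of $\Hil_v$. These projections are conserved. If they equal $1$ at $n$ sites, the energy is at least $E_0-Jn+(J+1)n$. The conclusion of Theorem \ref{thm:model} therefore also holds for a model with an odd number of spins $1/2$ per unit cell.

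\section{Bounds on the gap from below}

It remains to choose the hopping matrix. The building block is a stick of length $n$ with two orbitals $\ket{j,\pm}$ per site and a mass $\mu\ge0$:
\begin{equation}\label{stick}
D_\mu(u)=\sum_{j\in\Z_n}\Big(\beta\,\ket{j,+}\bra{j,-}-\beta^{-1}u_j\,\ket{j,-}\bra{j+1,+}\Big)+{\rm h.c.},
\end{equation}
where $\beta\ge1$ solves $\beta-\beta^{-1}=\mu$. Suppose that $|u_j|=1$ and $\prod_ju_j=e^{i\theta}$. By a Fourier transform, the eigenvalues are $\pm\epsilon_\mu(\kappa)$, where
$$
\epsilon_\mu(\kappa)=\sqrt{\mu^2+2-2\cos\kappa},\qquad
\kappa\in\mathcal K_n(\theta)=\Big\{\frac{\theta+2\pi m}{n}:0\le m<n\Big\}.
$$
We write $S_n(\mu,\theta)=\sum_{\kappa\in\mathcal K_n(\theta)}\epsilon_\mu(\kappa)$. In Section 6 we prove that
\begin{equation}\label{casimir}
S_n(\mu,\theta)\le S_n(\mu,\pi),\qquad S_n(\mu,\pi)-S_n(\mu,0)\ge\frac{e^{-n\mu}}{n}.
\end{equation}
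In all applications of Theorem \ref{thm:model}, $u^*$ is a flat configuration with $\theta_i=\pi$ in every periodic direction.

\subsection{Independent sticks}

\begin{theorem}[Two dimensions]\label{thm:2d}
Let $L\ge4$ be even. In each of the following cases there is a Hamiltonian of the form \eqref{model}, with uniformly bounded terms, that has a unique ground state and the stated gap.
\begin{itemize}
\item[(1)] On $\Z_L\times\{1,\dots,M\}$ with $M\le e^L$, one has $\gamma\ge(1+\log M)/(3L)$.
\item[(2)] On $\Z_L\times\{1,\dots,L+1\}$, one has $\gamma\ge\log(L+2)/(4(L+1))$. Here the Hamiltonian is the restriction of one interaction on $\Z\times\{1,2,\dots\}$, which does not depend on $L$.
\item[(3)] On $\Z_L\times\Z_{L+1}$, one has $\gamma\ge\log L/(2(L+1))$. Here the interaction is translation invariant in both directions.
\end{itemize}
\end{theorem}

\begin{proof}
On the cylinder, let $\hop(u)$ be the direct sum over the rows $y$ of the matrices \eqref{stick}, with masses $\mu_y\in(0,1]$. If $e^{i\theta_y}$ is the product of $u$ along the row $y$, then
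$$
E(u)=-2\sum_yS_L(\mu_y,\theta_y).
$$
Condition (a) of Theorem \ref{thm:model} follows from \eqref{casimir}. The only other flat class has $\theta_y=0$ in all rows. Hence
\begin{equation}\label{rows}
\gamma\ge\min\Big(\min_y\mu_y,\;\frac2L\sum_ye^{-L\mu_y}\Big).
\end{equation}

For (1) we take $\mu_y=\mu=(1+\frac12\log M)/L$, which is at most $1$. The second entry in \eqref{rows} is then $2\sqrt M/(eL)$. Since $\sqrt M\ge1+\frac12\log M$, we get $\gamma\ge2\mu/e\ge(1+\log M)/(3L)$.

For (2) we take $\mu_y=\log(y+1)/(4y)$, which decreases in $y$. More than $L/2$ of the rows have $y>L/2$, and these satisfy $L\mu_y\le\frac12\log(L+2)$. The second entry in \eqref{rows} is therefore at least $(L+2)^{-1/2}$, which exceeds $\mu_{L+1}$.

When the interaction on the half-plane is restricted to the cylinder, the top row keeps the orbitals $f_{v,b}$ of the bonds that were cut. To deal with them, we include in the interaction the number operator of each $f_{v,b}$ as a one-site term, and subtract it again from the term of the bond $b$. This changes nothing for the bonds inside the cylinder. The leftover orbitals are decoupled from the rest, are empty in the ground state, and have gap $1$. The proof of Theorem \ref{thm:model} is unaffected.

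For (3) we put a stick along every row and, on separate orbitals, along every column. All have the mass $\mu=\log L/(2(L+1))$. Condition (a) holds as before. By \eqref{casimir}, a flat configuration with $\theta_1=0$ or $\theta_2=0$ costs at least $\frac{2L}{L+1}e^{-(L+1)\mu}\ge L^{-1/2}\ge\mu$.
\end{proof}

For odd $M$ a cross-section has half-odd-integer spin, so (1) is part (ii) of the Main Result.

\subsection{A fixed translation invariant interaction}

In three or more dimensions the mass need not be put in by hand. A sheet of massless Dirac fermions of width $W$ decomposes into sticks, the lightest of which have a mass of order $1/W$. The remaining directions provide many copies of the sheet.

To control the gauge fields that are not flat, we use the flux phase theorem of Lieb \cite{Lieb,MN}, in the following form. Consider the Hermitian nearest-neighbor hopping matrices, with amplitudes of modulus one, on a periodic square lattice whose sides are even and at least $4$. The minimum of the sum of the negative eigenvalues is attained by a matrix with flux $\pi$ through every elementary square.

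\begin{theorem}[Three and more dimensions]\label{thm:3d}
For each $d\ge3$ there is a translation invariant interaction of the form \eqref{model} on $\Z^d$ with the following property. If $L\ge4$ is even, $W\ge3$ is odd and $2\pi L\le W\log W$, then on $\Z_L\times\Z_W^{d-1}$ the ground state is unique and
$$
\gamma\ge\frac1{6W}.
$$
\end{theorem}

\begin{proof}
For each direction $i\ne2$ we put a sheet on every coordinate plane spanned by the directions $i$ and $2$. Different sheets use different orbitals. A sheet has four orbitals per site, and its hopping matrix at $u\equiv1$ is
\begin{equation}\label{sheet}
D_0\otimes1+\Sigma\otimes D_0,\qquad\Sigma\ket{j,\pm}=\pm\ket{j,\pm},
\end{equation}
where the two factors refer to the directions $i$ and $2$. For general $u$, each amplitude across a bond $b$ is multiplied by $u_b$. Nothing in this definition depends on $L$ or $W$.

Let $n$ be the period in the direction $i$, so that $n=L$ or $n=W$. For $u$ with values $\pm1$, a sheet is a hopping matrix with amplitudes of modulus one on a periodic square lattice of size $2n\times2W$. If $u$ is flat, the flux through every elementary square is $\pi$, because $\Sigma$ alternates in sign.

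Matrices with these fluxes are classified, up to conjugation by a diagonal unitary, by their phases around the two periodic directions. Each is therefore equivalent to \eqref{sheet} with boundary angles $\theta_i$ and $\theta_2$ in the two factors. Since $\Sigma$ anticommutes with $D_0$, the square of \eqref{sheet} is $D_0^2\otimes1+1\otimes D_0^2$. The spectrum is symmetric about $0$. Including the spin, the energy of the sheet is
\begin{equation}\label{Esheet}
\mathcal E(\theta_i,\theta_2)=-4\sum_{\kappa\in\mathcal K_W(\theta_2)}S_n(\epsilon_0(\kappa),\theta_i)
=-4\sum_{\kappa\in\mathcal K_n(\theta_i)}S_W(\epsilon_0(\kappa),\theta_2).
\end{equation}
By \eqref{casimir}, replacing either angle by $\pi$ does not increase $\mathcal E$. By the flux phase theorem, $\mathcal E(\pi,\pi)$ is then a lower bound on the energy of the sheet for every $u$. It is attained by $u^*$ in all sheets at once. This proves condition (a) of Theorem \ref{thm:model}.

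For $u^*$, all eigenvalues have modulus at least $\epsilon_0(\pi/W)=2\sin(\pi/2W)\ge2/W$. This gives condition (c).

For condition (b), we keep only the term $\kappa=\pi/W$ in the first sum of \eqref{Esheet}, and use $\epsilon_0(\pi/W)\le\pi/W$. By \eqref{casimir},
\begin{equation}\label{excess}
\mathcal E(0,\theta_2)\ge\mathcal E(0,\pi)\ge\mathcal E(\pi,\pi)+\frac4n\,e^{-\pi n/W}.
\end{equation}
Let $u$ be flat and not equivalent to $u^*$. Suppose first that $\theta_i=0$ for some $i\ge2$. Then there is a sheet with both periods equal to $W$ and one angle equal to $0$. For such a sheet $\mathcal E$ is symmetric in the two angles, so \eqref{excess} gives an excess energy of at least $4e^{-\pi}/W\ge1/(6W)$.

In the remaining case $\theta_1=0$. There are $W^{d-2}\ge W$ sheets with $i=1$, and by \eqref{excess} their total excess energy is at least
$$
\frac{4W}{L}\,e^{-\pi L/W}\ge\frac{4\sqrt W}{L}\ge\frac{8\pi}{\sqrt W\log W}\ge\frac1W .
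$$
Since $|\Lambda|$ is even, Theorem \ref{thm:model} applies with $g=1/(6W)$.
\end{proof}

Given $L$, let $W$ be the smallest odd integer with $W\log W\ge2\pi L$. Then $W=(2\pi+o(1))L/\log L$. For large $L$ we have $W\le L$ and, as $12\pi<40$, also $\gamma\ge\log L/(40L)$. This is part (iii) of the Main Result. The cross-section has an odd number of sites, so Theorem \ref{thm:upper} shows that the gap of this model is exactly of order $\log L/L$.

\section{Results for a single stick}

We now prove \eqref{casimir}.

\begin{lemma}[Dependence on the boundary condition]
For all $n\ge1$, $\mu\ge0$ and real $\theta$, one has $S_n(\mu,\theta)\le S_n(\mu,\pi)$. Moreover,
$$
S_n(\mu,\pi)-S_n(\mu,0)\ge\frac4\pi\,\frac{e^{-n\mu}}{n}.
$$
\end{lemma}

\begin{proof}
For $\omega>0$ define $a=a(\omega)>0$ by $2\sinh(a/2)=\sqrt{\mu^2+\omega^2}$. Then $\omega^2+\epsilon_\mu(\kappa)^2=2\cosh a-2\cos\kappa$. We use the identities
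$$
\epsilon=\frac1\pi\int_0^\infty\log\Big(1+\frac{\epsilon^2}{\omega^2}\Big)d\omega,\qquad
\prod_{\kappa\in\mathcal K_n(\theta)}(2\cosh a-2\cos\kappa)=2\cosh na-2\cos\theta .
$$
They give
$$
S_n(\mu,\pi)-S_n(\mu,\theta)=\frac1\pi\int_0^\infty\log\frac{\cosh na+1}{\cosh na-\cos\theta}\,d\omega\ge0 .
$$
For $\theta=0$ the integrand is
$$
2\log\coth(na/2)=4\,{\rm artanh}(e^{-na})\ge4e^{-na}.
$$
Finally, $a\le\sqrt{\mu^2+\omega^2}\le\mu+\omega$, and $\int_0^\infty e^{-n(\mu+\omega)}d\omega=e^{-n\mu}/n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} I.~Affleck and E.~H.~Lieb, A proof of part of Haldane's conjecture on spin chains, Lett. Math. Phys. {\bf 12} (1986) 57--69.

\bibitem{AALV} D.~Aharonov, I.~Arad, Z.~Landau and U.~Vazirani, The detectability lemma and quantum gap amplification, Proc. 41st ACM Symposium on Theory of Computing (2009) 417--426.

\bibitem{AAV} A.~Anshu, I.~Arad and T.~Vidick, Simple proof of the detectability lemma and spectral gap amplification, Phys. Rev. B {\bf 93} (2016) 205142.

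\bibitem{BBDF} S.~Bachmann, A.~Bols, W.~De Roeck and M.~Fraas, A many-body index for quantum charge transport, Commun. Math. Phys. {\bf 375} (2020) 1249--1272.

\bibitem{BCNS} O.~Bolina, P.~Contucci, B.~Nachtergaele and S.~Starr, Finite-volume excitations of the 111 interface in the quantum XXZ model, Commun. Math. Phys. {\bf 212} (2000) 63--91, arXiv:math-ph/9908018.

\bibitem{GH} D.~Gosset and Y.~Huang, Correlation length versus gap in frustration-free systems, Phys. Rev. Lett. {\bf 116} (2016) 097202.

\bibitem{Has} M.~B.~Hastings, Lieb-Schultz-Mattis in higher dimensions, Phys. Rev. B {\bf 69} (2004) 104431.

\bibitem{HK} M.~B.~Hastings and T.~Koma, Spectral gap and exponential decay of correlations, Commun. Math. Phys. {\bf 265} (2006) 781--804.

\bibitem{Kit} A.~Kitaev, Anyons in an exactly solved model and beyond, Ann. Phys. {\bf 321} (2006) 2--111.

\bibitem{LL} M.~Lemm and A.~Lucia, On the critical finite-size gap scaling for frustration-free Hamiltonians, arXiv:2409.09685.

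\bibitem{LBKS} M.~Levin, F.~J.~Burnell, M.~Koch-Janusz and A.~Stern, Exactly soluble models for fractional topological insulators in two and three dimensions, Phys. Rev. B {\bf 84} (2011) 235145.

\bibitem{Lieb} E.~H.~Lieb, Flux phase of the half-filled band, Phys. Rev. Lett. {\bf 73} (1994) 2158--2161.

\bibitem{LR} E.~H.~Lieb and D.~W.~Robinson, The finite group velocity of quantum spin systems, Commun. Math. Phys. {\bf 28} (1972) 251--257.

\bibitem{LSM} E.~Lieb, T.~Schultz and D.~Mattis, Two soluble models of an antiferromagnetic chain, Ann. Phys. {\bf 16} (1961) 407--466.

\bibitem{MN} N.~Macris and B.~Nachtergaele, On the flux phase conjecture at half-filling: an improved proof, J. Stat. Phys. {\bf 85} (1996) 745--761.

\bibitem{MS} R.~Moessner and S.~L.~Sondhi, Resonating valence bond phase in the triangular lattice quantum dimer model, Phys. Rev. Lett. {\bf 86} (2001) 1881--1884.

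\bibitem{NS1} B.~Nachtergaele and R.~Sims, Lieb-Robinson bounds and the exponential clustering theorem, Commun. Math. Phys. {\bf 265} (2006) 119--130.

\bibitem{NS2} B.~Nachtergaele and R.~Sims, A multi-dimensional Lieb-Schultz-Mattis theorem, Commun. Math. Phys. {\bf 276} (2007) 437--472.

\bibitem{Osh} M.~Oshikawa, Commensurability, excitation gap, and topology in quantum many-particle systems on a periodic lattice, Phys. Rev. Lett. {\bf 84} (2000) 1535--1538.

\bibitem{YOA} M.~Yamanaka, M.~Oshikawa and I.~Affleck, Nonperturbative approach to Luttinger's theorem in one dimension, Phys. Rev. Lett. {\bf 79} (1997) 1110--1113.

\bibitem{YL} H.~Yao and D.-H.~Lee, Fermionic magnons, non-Abelian spinons, and the spin quantum Hall effect from an exactly solvable spin-1/2 Kitaev model with SU(2) symmetry, Phys. Rev. Lett. {\bf 107} (2011) 087205.

\end{thebibliography}

\end{document}
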